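\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Boundary measure and exponential bases]{Boundary-measure obstructions to exponential bases}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
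A bounded set of positive measure in $\R^d$ is spectral if its $L^2$ space has an orthogonal basis of exponentials. Matolcsi asked in 2005 whether a spectral set can be nowhere dense, and for $d\ge2$ the question has been open even for Cantor sets. We prove that no compact nowhere dense set is spectral, in any dimension. More generally, the closure $K$ of a spectral set $\Omega$ satisfies $\lambda(K)+\lambda(\intr K)\ge2\lambda(\Omega)$. Hence the answer is negative for every nowhere dense set that fills more than half of its closure; the other nowhere dense sets are not covered. The proof shows that the doubling of measure seen in Dong's Cantorvals with boundaries of positive measure is unavoidable, and these Cantorvals show that the inequality is sharp. We also prove that a compact set has a null boundary if it weakly tiles its complement or has a Riesz basis of exponentials. In particular, no Cantor set of positive measure has a Riesz basis of exponentials.
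\end{abstract}

\maketitle

\section{Introduction}

For $\xi\in\R^d$ put $e_\xi(x)=e^{2\pi i\xi\cdot x}$. Let $\Omega\subset\R^d$ be a bounded measurable set of positive Lebesgue measure $\lambda(\Omega)$. A set $\Lambda\subset\R^d$ is \emph{orthogonal} for $\Omega$ if the functions $e_\xi$, $\xi\in\Lambda$, are pairwise orthogonal in $L^2(\Omega)$. If they are also complete, then $\Lambda$ is a \emph{spectrum} and $\Omega$ is \emph{spectral}. Fuglede~\cite{Fuglede} conjectured that the spectral sets are exactly the translational tiles. This is true for convex bodies~\cite{LM} and false in general \cite{Tao,Matolcsi}, even in the plane~\cite{Zhang}.

It is therefore natural to ask which properties of tiles are shared by spectral sets. A bounded tile cannot be nowhere dense, since finitely many of its translates cover almost all of a ball. Matolcsi~\cite{Matolcsi} asked whether a bounded nowhere dense set can be spectral. The basic candidates are the Cantor sets of positive measure. For $d=1$, Iosevich and Kolountzakis \cite[Corollary~1.6]{IK} deduced a negative answer from the periodicity of spectra, which fails for $d\ge2$. Kolountzakis, Lev and Matolcsi \cite[Section~1.6]{KLM} proved that a symmetric Cantor set of positive measure in $\R$ cannot weakly tile its complement (Definition~\ref{def:tiling}), so that its product with a bounded set is never spectral. They list the case $d\ge2$ as an open problem, and we know of no later progress on it.

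Less is known when orthogonal bases are replaced by Riesz bases. These exist on all finite unions of intervals~\cite{KN}. The first set without a Riesz basis of exponentials was found by Kozma, Nitzan and Olevskii~\cite{KNO}. Recently Wan~\cite{Wan} and Ortega-Cerd{\`a}~\cite{OC} added balls, triangles and other domains, and Lee~\cite{Lee} added the infinite unions of separated intervals that accumulate at a single point. All these sets have null boundaries. To our knowledge, the case of Cantor sets has not been decided even on the line.

We approach both problems through the Lebesgue measure of the boundary. Write
\[
D^+(\Lambda)=\limsup_{R\to\infty}\ \sup_{z\in\R^d}\frac{\#(\Lambda\cap(z+[0,R]^d))}{R^d}
\]
for the upper Beurling density. The results can be summarized in one statement.

\begin{maintheorem}
Let $d\ge1$, and let $\Omega\subset\R^d$ be a bounded measurable set of positive measure.
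\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\Lambda$ is orthogonal for $\Omega$ and $K\supset\Omega$ is compact, then
\[
D^+(\Lambda)\,\lambda(\Omega\cap\partial K)\le\lambda(\Omega)\,\lambda(K\setminus\Omega).
\]
If $\Omega$ is spectral, then $\lambda(K)+\lambda(\intr K)\ge2\lambda(\Omega)$. Thus a nowhere dense set is not spectral if it is compact or, more generally, if $\lambda(\cl\Omega)<2\lambda(\Omega)$.
\item If $\Omega$ is compact and weakly tiles its complement, or if $\Omega$ is compact or open and has a Riesz basis of exponentials, then $\lambda(\partial\Omega)=0$. Thus a compact nowhere dense set has neither property.
\item For all $s\in[0,1]$ and $\varepsilon>0$ there is a spectral set of measure $1$ in $\R^d$ whose closure $K$ satisfies $\lambda(K)\le2-s$ and $\lambda(\intr K)\le s+\varepsilon$.
\end{enumerate}
\end{maintheorem}

Part~(i) consists of Theorem~\ref{thm:doubling} and Corollary~\ref{cor:nowhere}, part~(ii) of Theorems~\ref{thm:weak} and~\ref{thm:riesz}, and part~(iii) is Theorem~\ref{thm:sharp}. For compact sets this settles Matolcsi's question, together with its versions for weak tilings and for Riesz bases. We do not decide the question for nowhere dense sets with $\lambda(\cl\Omega)\ge2\lambda(\Omega)$ in dimensions $d\ge2$. By~(iii), in that range the ratio $\lambda(\intr\cl\Omega)/\lambda(\Omega)$ has no positive lower bound over spectral sets.

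Part~(i) is illustrated by the work of Dong~\cite{Dong} on the hybrid Cantorvals of Pratsiovytyi, Vynnyshyn and Vynnyshyn~\cite{PVV}. At every scale the digits of such a set form a complete residue system, so its integer translates cover the line. Nearly all digits are isolated, so most points of the set can be made to lie next to gaps at all scales. The two properties are compatible because the gaps are filled modulo~$1$ by a second layer of the set, which brings its measure close to~$2$. We show that a second layer is always present. The integers are replaced by the weak tiling measure of Lev and Matolcsi~\cite{LM}, and we pass from the gaps to the whole boundary by a closedness argument, which resembles the one in the support dichotomy of \cite[Theorem~3.3]{Dong}. The symmetry of the measure then bounds the size of the second layer from below. The closest earlier result is \cite[Theorem~3.6]{LM}, which says that a bounded \emph{open} spectral set has a null boundary.

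For a Riesz basis no positive tiling measure is available. We expand one bump function on several translates of $\Omega$, a device taken from \cite{KNO,Wan}, and use one translate for each of many widely separated scales. In a step that resembles the isolated digit criterion \cite[Theorem~4.2]{Dong}, we discard a small set of exceptional boundary points at every scale. At a surviving point the errors from different scales have nearly disjoint supports, so their average is small. This is a finite counterpart of the obstruction by nested projections in \cite{OC,Lee}.

Section~\ref{sec:measures} constructs the tiling measures, and Section~\ref{sec:doubling} applies them to spectral sets and weak tilings. Riesz bases are the subject of Section~\ref{sec:riesz}. In Section~\ref{sec:sharp} we return to digit expansions to prove sharpness, and we determine which hybrid Cantorvals have exponential bases.

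\section{Orthogonal exponentials and tiling measures}\label{sec:measures}

Throughout, $\Omega$ is bounded and has positive measure. After removing a null set we may assume that it is Borel. We write $\lambda$ for Lebesgue measure in every dimension, $B(x,r)$ for the open ball, and $\widehat f(\xi)=\int f\,\overline{e_\xi}\,d\lambda$.

\begin{definition}\label{def:tiling}
A \emph{tiling measure} for $\Omega$ is a positive locally finite Borel measure $\nu$ on $\R^d$ such that
\[
(\one_\Omega*\nu)(x)=\nu(x-\Omega)=1\qquad\text{for almost every }x\in\R^d.
\]
Following~\cite{LM}, we say that $\Omega$ \emph{weakly tiles its complement} if $\one_\Omega*\nu_0=\one_{\R^d\setminus\Omega}$ almost everywhere for some positive locally finite measure $\nu_0$. In that case $\delta_0+\nu_0$ is a tiling measure.
\end{definition}

Since $\widehat{\one}_\Omega$ has no zeros near the origin, an orthogonal set is uniformly separated and has finite upper density. We need the following case of Landau's density theorem~\cite{Landau}.

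\begin{lemma}\label{lem:landau}
If $\Lambda$ is a spectrum of $\Omega$, then $D^+(\Lambda)\ge\lambda(\Omega)$.
\end{lemma}

\begin{proof}
Parseval's identity for $e_\eta$ reads $\sum_{\xi\in\Lambda}|\widehat{\one}_\Omega(\xi-\eta)|^2=\lambda(\Omega)^2$. Integrating over $\eta\in P=[0,R]^d$ and using Plancherel's theorem, we get
\[
\lambda(\Omega)^2R^d=\int|\widehat{\one}_\Omega(z)|^2\,\#(\Lambda\cap(z+P))\,dz\le\lambda(\Omega)\sup_z\#(\Lambda\cap(z+P)).\qedhere
\]
\end{proof}

For spectra, the next lemma is due to Lev and Matolcsi \cite[Section~3]{LM}. The atom at the origin is the central Bragg peak of diffraction theory; compare~\cite{Hof}. We give a proof that does not use completeness.

\begin{lemma}[Central atom]\label{lem:atom}
Let $\Lambda$ be orthogonal for $\Omega$, with $D^+(\Lambda)>0$. Then $\Omega$ has an even tiling measure $\nu$ such that
\[
\nu(\{0\})\ge\frac{D^+(\Lambda)}{\lambda(\Omega)}.
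\]
\end{lemma}

\begin{proof}
Choose cubes $P_k$ of side $R_k\to\infty$ such that the numbers $N_k=\#(\Lambda\cap P_k)$ are positive and $N_k/R_k^d\to D^+(\Lambda)$. Put
\[
p_k=\sum_{\xi\in\Lambda\cap P_k}e_\xi,\qquad d\nu_k(t)=\frac{|p_k(t)|^2}{N_k\lambda(\Omega)}\,dt.
\]
Each $\nu_k$ is even, and orthogonality gives $\nu_k(x-\Omega)=1$ for every $x$. If $L$ is compact, then by Fubini's theorem
\[
\lambda(\Omega)\,\nu_k(L)\le\int_{L+\cl\Omega}\nu_k(x-\Omega)\,dx=\lambda(L+\cl\Omega).
\]
Passing to a subsequence, we may therefore assume that $\nu_k$ converges vaguely to an even positive locally finite measure $\nu$. If $\varphi$ is continuous with compact support, then so is $\Phi(t)=\int_\Omega\varphi(t+u)\,du$, and
\[
\int\varphi(x)\,\nu(x-\Omega)\,dx=\int\Phi\,d\nu=\lim_{k\to\infty}\int\Phi\,d\nu_k=\int\varphi\,d\lambda.
\]
Hence $\nu$ is a tiling measure.

Fix $\delta>0$ and a smooth function $\chi$ supported in $B(0,\delta)$, with $0\le\chi\le1$ and $\chi(0)=1$. Let $P_k'$ be the cube of side $R_k+2\sqrt{R_k}$ concentric with $P_k$. Since $\int\widehat\chi=1$, we have
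\[
\Bigl|\int_{P_k'}\widehat\chi(\eta-\xi)\,d\eta-1\Bigr|\le\tau_k:=\int_{|u|\ge\sqrt{R_k}}|\widehat\chi(u)|\,du\qquad(\xi\in P_k),
\]
and $\tau_k\to0$. For large $k$, Plancherel's theorem and the Cauchy--Schwarz inequality on $P_k'$ give
\[
\int|\chi p_k|^2\,d\lambda=\int\Bigl|\sum_{\xi\in\Lambda\cap P_k}\widehat\chi(\eta-\xi)\Bigr|^2d\eta\ge\frac{(1-\tau_k)^2N_k^2}{\lambda(P_k')}.
\]
Dividing by $N_k\lambda(\Omega)$ and letting $k\to\infty$, we obtain $\nu(B(0,\delta))\ge\int\chi^2\,d\nu\ge D^+(\Lambda)/\lambda(\Omega)$. Now let $\delta\to0$.
\end{proof}

\section{Gaps and the doubling inequality}\label{sec:doubling}

\subsection{From gaps to the boundary}
A point outside $\Omega$ is covered entirely by nonzero translates of $\Omega$. The next lemma shows that the closures of these translates still cover every limit of exterior points.

\begin{lemma}[Second layer]\label{lem:layer}
Let $\nu$ be a tiling measure for $\Omega$, and let $K\supset\Omega$ be compact. Then
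\[
\nu(x-K)\ge1+\nu(\{0\})\qquad(x\in\partial K).
\]
\end{lemma}

\begin{proof}
Let $\nu'$ be the restriction of $\nu$ to $\R^d\setminus\{0\}$, and let $K_\delta$ be the closed $\delta$-neighborhood of $K$. Fix $x\in\partial K$ and $\delta>0$. The set $B(x,\delta)\setminus K$ is open and nonempty, so it contains a point $y$ with $\nu(y-\Omega)=1$. We have $0\notin y-\Omega$ and $y-\Omega\subset x-K_\delta$. Therefore
\[
\nu'(x-K_\delta)\ge\nu'(y-\Omega)=1.
\]
The compact sets $x-K_\delta$ have finite measure and decrease to $x-K$ as $\delta\to0$. Hence $\nu'(x-K)\ge1$. Since $x\in K$, the set $x-K$ also contains the origin.
\end{proof}

\begin{theorem}[Compact weak tiles]\label{thm:weak}
If a compact set $\Omega\subset\R^d$ of positive measure weakly tiles its complement, then $\lambda(\partial\Omega)=0$. In particular, $\Omega$ has nonempty interior.
\end{theorem}

\begin{proof}
There is a tiling measure with $\nu(\{0\})\ge1$. By Lemma~\ref{lem:layer} with $K=\Omega$, the function $\nu(x-\Omega)$ is at least $2$ on $\partial\Omega$. This function equals $1$ almost everywhere.
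\end{proof}

\subsection{The measure of the second layer}
When $\Omega$ is not closed, the additional covering can be supplied by $K\setminus\Omega$. If $\nu$ is even, we can estimate how large this set has to be.

\begin{theorem}[Doubling inequality]\label{thm:doubling}
Let $\Lambda$ be orthogonal for $\Omega$, and let $K\supset\Omega$ be compact. Then
\begin{equation}\label{eq:doubling}
D^+(\Lambda)\,\lambda(\Omega\cap\partial K)\le\lambda(\Omega)\,\lambda(K\setminus\Omega).
\end{equation}
If $\Omega$ is spectral, then
\begin{equation}\label{eq:contents}
\lambda(K)+\lambda(\intr K)\ge2\lambda(\Omega).
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $D^+(\Lambda)>0$. Let $\nu$ be given by Lemma~\ref{lem:atom}, and put $W=K\setminus\Omega$. Since $\nu(x-\Omega)=1$ almost everywhere, Lemma~\ref{lem:layer} gives $\nu(x-W)\ge\nu(\{0\})$ for almost every $x\in\partial K$. Integrating over $\Omega\cap\partial K$ and substituting $z=x-t$, we get
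\[
\nu(\{0\})\,\lambda(\Omega\cap\partial K)\le\iint\one_\Omega(x)\one_W(x-t)\,dx\,d\nu(t)=\int_W\nu(\Omega-z)\,dz.
\]
As $\nu$ is even, $\nu(\Omega-z)=\nu(z-\Omega)=1$ for almost every $z$. The last integral is thus $\lambda(W)$, and \eqref{eq:doubling} follows from the lower bound for $\nu(\{0\})$.

If $\Lambda$ is a spectrum, then \eqref{eq:doubling} and Lemma~\ref{lem:landau} give $\lambda(\Omega\cap\partial K)\le\lambda(K)-\lambda(\Omega)$. Adding the inequality $\lambda(\Omega\cap\intr K)\le\lambda(\intr K)$ proves~\eqref{eq:contents}.
\end{proof}

\begin{corollary}\label{cor:nowhere}
If $\Omega$ is nowhere dense, then every orthogonal set $\Lambda$ satisfies
\[
D^+(\Lambda)\le\lambda(\cl\Omega\setminus\Omega).
\]
Consequently, $\Omega$ is not spectral if $\lambda(\cl\Omega)<2\lambda(\Omega)$. If $\Omega$ is also compact, then every orthogonal set has density zero.
\end{corollary}

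\begin{proof}
Take $K=\cl\Omega$ in~\eqref{eq:doubling}, so that $\partial K=K\supset\Omega$, and use Lemma~\ref{lem:landau}.
\end{proof}

\begin{example}\label{ex:hypotheses}
Let $F\subset[0,1)$ be a Cantor set of positive measure. The set
\[
\Omega=F\cup\bigl(1+([0,1)\setminus F)\bigr)
\]
is a fundamental domain of $\Z$, so it has the spectrum $\Z$. For $K=F\cup[1,2]$, both sides of~\eqref{eq:doubling} equal $\lambda(F)$. Since $\lambda(\partial\Omega)>0$, the topological hypotheses in part~(ii) of the Main Theorem cannot be omitted.

Boundedness is needed as well; compare~\cite{KLM}. If disjoint Cantor sets $F_n\subset[0,1)$ cover almost all of $[0,1)$, then $\bigcup_{n\ge1}(F_n+n)$ is closed and nowhere dense and has the spectrum~$\Z$.
\end{example}

\section{Riesz bases and exceptional boundary points}\label{sec:riesz}

The system $(e_\xi)_{\xi\in\Lambda}$ is a \emph{Riesz basis} on $\Omega$ if it is complete in $L^2(\Omega)$ and there are constants $0<\alpha\le\beta<\infty$ such that
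\begin{equation}\label{eq:riesz}
\alpha\sum_\xi|c_\xi|^2\le\Bigl\|\sum_\xi c_\xi e_\xi\Bigr\|_{L^2(\Omega)}^2\le\beta\sum_\xi|c_\xi|^2
\end{equation}
for all finitely supported families $(c_\xi)$. A translation multiplies each $e_\xi$ by a unimodular constant. The system is therefore a Riesz basis, with the same constants, on every translate of $\Omega$.

\subsection{Determining sets}
The following notion lets us treat open and compact sets at the same time. Functions on a cube $C$ are extended by zero to $\R^d$, and $\|\cdot\|$ is the $L^2$ norm.

\begin{definition}\label{def:determining}
Let $V$ be a closed subspace of $L^2(C)$ and let $M\ge1$. A measurable set $U\subset C$ is \emph{$M$-determining} for $V$ if every function in $L^2(U)$ is the restriction of an element of $V$, and
\[
\|g\|\le M\|g\one_U\|\qquad(g\in V).
\]
\end{definition}

\begin{lemma}\label{lem:graph}
Suppose that $\Omega$ has a Riesz basis of exponentials, and let $C$ be a cube containing a translate of $\Omega$. There are a closed subspace $V\subset L^2(C)$ and $M\ge1$ with the following property. Every translate $U\subset C$ of $\Omega$ is $M$-determining for $V$, and $C\setminus U$ is $M$-determining for $V^\perp$.
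\end{lemma}

\begin{proof}
For distinct $\xi,\eta\in\Lambda$, the inequality~\eqref{eq:riesz} gives $2\alpha\le4\pi^2|\xi-\eta|^2\int_\Omega|x|^2\,dx$, so $\Lambda$ is uniformly separated. Choose a Schwartz function $\varphi$ with $|\varphi|\ge1$ on $C$ whose Fourier transform has such a small support that the functions $\varphi e_\xi$, $\xi\in\Lambda$, are orthogonal in $L^2(\R^d)$. It follows that $Tc=\sum_\xi c_\xi e_\xi$ defines a bounded operator $T\colon\ell^2(\Lambda)\to L^2(C)$.

For a translate $U\subset C$ of $\Omega$, the map $c\mapsto(Tc)|_U$ is an isomorphism onto $L^2(U)$ and is bounded below by $\sqrt\alpha$. Hence the range $V$ of $T$ is closed, and $U$ is $M$-determining for $V$ with $M=\|T\|/\sqrt\alpha$. Equivalently, $V$ is the graph of an operator $J\colon L^2(U)\to L^2(C\setminus U)$ with $1+\|J\|^2\le M^2$. Then $V^\perp$ is the graph of $-J^*\colon L^2(C\setminus U)\to L^2(U)$, and $\|J^*\|=\|J\|$.
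\end{proof}

\subsection{Selection of scales}
The proof tolerates an arbitrary second factor, so we state the result for products. For $m=0$ the factor $S$ is omitted.

\begin{theorem}[Null boundary theorem]\label{thm:riesz}
Let $E\subset\R^n$ be a compact set or a bounded open set with $\lambda(\partial E)>0$. Let $S\subset\R^m$, $m\ge0$, be a bounded measurable set of positive measure. Then $E\times S$ has no Riesz basis of exponentials.
\end{theorem}

\begin{proof}
Suppose that such a basis exists. Let $X$ be the closed $1$-neighborhood of $\partial E$, and choose a cube $C\subset\R^{n+m}$ that contains $B(0,1)\times S$ and all the sets $(E-x)\times S$, $x\in X$. For $x\in X$ put
\[
\begin{aligned}
G&=E,&\quad U_x&=(E-x)\times S&\quad&\text{if $E$ is open},\\
G&=\R^n\setminus E,&\quad U_x&=C\setminus\bigl((E-x)\times S\bigr)&\quad&\text{if $E$ is compact}.
\end{aligned}
\]
In both cases $G$ is open and $\partial G=\partial E$. By Lemma~\ref{lem:graph}, all the sets $U_x$ are $M$-determining for one closed subspace of $L^2(C)$, which we denote by $V$.

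For $\delta>0$ let
\[
H(\delta)=\{u\in G:\dist(u,\R^n\setminus G)\le\delta\}.
\]
These sets are bounded and decrease to the empty set as $\delta\to0$, so $\lambda(H(\delta))\to0$. If $x,y\in X$ and $|x-y|\le\delta$, then
\begin{equation}\label{eq:shell}
U_x\setminus U_y=\bigl((G-x)\setminus(G-y)\bigr)\times S\subset(H(\delta)-x)\times S.
\end{equation}

Fix an integer $N>M^2(1+2M)^2$. We choose numbers $1=\delta_1>\dots>\delta_{N+1}>0$ and finite sets $Y_1,\dots,Y_N\subset G\cap X$ by induction. Given $\delta_j$, use the compactness of $\partial G$ to choose $Y_j$ so that every point of $\partial G$ is within distance $\delta_j$ of $Y_j$. Then take $\delta_{j+1}$ so small that
\begin{equation}\label{eq:scales}
\#Y_j\cdot\lambda(H(\delta_{j+1}))\le\frac{\lambda(\partial G)}{4N^2}.
\end{equation}
Next choose $r\in(0,1)$ such that $B(y,r)\subset G$ for all $y\in Y=Y_1\cup\dots\cup Y_N$, and such that the set
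\[
X_0=\bigl\{x\in\partial G:\lambda(B(x,r)\cap G)\le\lambda(B(x,r))/N\bigr\}
\]
has measure greater than $\lambda(\partial G)/2$. The second condition holds for all small $r$ by the Lebesgue density theorem, because $G$ is disjoint from $\partial G$.

Let $\psi$ be the positive multiple of the indicator of $B(0,r)\times S$ with $\|\psi\|=1$. Then $\psi$ vanishes outside $U_y$ for every $y\in Y$, whereas
\begin{equation}\label{eq:bump}
\|\psi\one_{U_x}\|\le N^{-1/2}\qquad(x\in X_0).
\end{equation}
For $y\in Y$ let $g_y\in V$ be the function that equals $\psi$ on $U_y$. It satisfies $\|g_y\|\le M$.

Put $W_j(x)=(H(\delta_j)-x)\times S$. Call $x\in\R^n$ \emph{exceptional at scale $j$} if
\[
\|g_y\one_{W_{j+1}(x)}\|^2>M^2/N\qquad\text{for some }y\in Y_j.
\]
For each $y$, Fubini's theorem gives
\[
\int_{\R^n}\|g_y\one_{W_{j+1}(x)}\|^2\,dx\le M^2\lambda(H(\delta_{j+1})).
\]
By Markov's inequality and~\eqref{eq:scales}, the points exceptional at scale $j$ form a set of measure at most $\lambda(\partial G)/(4N)$. Discarding them for $j=1,\dots,N$ removes less than half of $X_0$. Fix a remaining point $x\in X_0$, choose $y_j\in Y_j$ with $|x-y_j|\le\delta_j$, and set
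\[
g=\frac1N\sum_{j=1}^Ng_{y_j}\in V.
\]
Every $g_{y_j}$ equals $\psi$ on $B(0,r)\times S$, so $\|g\|\ge1$.

On the other hand, $g_{y_j}-\psi$ vanishes on $U_{y_j}$, and $\psi$ vanishes outside $U_{y_j}$. Hence
\[
(g_{y_j}-\psi)\one_{U_x}=g_{y_j}\one_{U_x\setminus U_{y_j}},
\]
and by~\eqref{eq:shell} this function vanishes outside $W_j(x)$. Write it as $u_j+v_j$, where $u_j$ is its part on $W_j(x)\setminus W_{j+1}(x)$ and $v_j$ is its part on $W_{j+1}(x)$. The sets $W_j(x)$ decrease with $j$, so the functions $u_j$ are pairwise orthogonal, and $\|u_j\|\le M$. Since $x$ is not exceptional, $\|v_j\|\le MN^{-1/2}$. Together with~\eqref{eq:bump}, this gives
\[
\|g\one_{U_x}\|\le\|\psi\one_{U_x}\|+\frac1N\Bigl\|\sum_{j=1}^Nu_j\Bigr\|+\frac1N\sum_{j=1}^N\|v_j\|\le\frac{1+2M}{\sqrt N}<\frac1M.
\]
This is impossible, because $U_x$ is $M$-determining and $\|g\|\ge1$.
\end{proof}

\begin{corollary}\label{cor:cantor}
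Let $E\subset\R^n$ be a compact nowhere dense set of positive measure. Then neither $E$ nor its product with a bounded set of positive measure has a Riesz basis of exponentials.
\end{corollary}

\begin{proof}
In this case $\partial E=E$.
\end{proof}

\section{Hybrid Cantorvals and sharpness}\label{sec:sharp}

\subsection{Nearly extremal sets}
Let $b_j\ge4$ be powers of $2$, put $Q_0=1$ and $Q_j=b_1\cdots b_j$, and let
\begin{equation}\label{eq:hybrid}
\begin{gathered}
D_j=\{0,2,\dots,b_j-2\}\cup\{b_j-1,b_j+1,\dots,2b_j-3\},\\
E=\Bigl\{\sum_{j=1}^\infty\frac{d_j}{Q_j}:d_j\in D_j\Bigr\}.
\end{gathered}
\end{equation}
The compact set $E$ is the hybrid Cantorval of~\cite{PVV}. Its digits $b_j-2$ and $b_j-1$ are the only two elements of $D_j$ at distance $1$. For the reader's convenience we recall the proof of the facts that we take from Dong's paper.

\begin{lemma}[{\cite[Section~4]{Dong}}]\label{lem:hybrid}
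The set~\eqref{eq:hybrid} satisfies
\[
E\subset[0,2),\qquad E+\Z=\R,\qquad\lambda(\partial E)\ge2\prod_{j=1}^\infty\Bigl(1-\frac2{b_j}\Bigr).
\]
\end{lemma}

\begin{proof}
We have $\max E<\sum_j(2b_j-2)/Q_j=2$. Each $D_j$ is a complete residue system modulo $b_j$. By induction on $n$, the closed set $E+\Z$ therefore contains $Q_n^{-1}\Z$, and so it is all of $\R$.

To a word $(d_1,\dots,d_n)$ with value $\sigma=\sum_{j\le n}d_j/Q_j$ assign the interval $[\sigma,\sigma+2/Q_n)$. It contains the intervals of all extensions of the word. The points of $E$ that begin with the word form a compact subset of it, which contains $\sigma$ and must be proper. If $d_j\notin\{b_j-2,b_j-1\}$ for all $j\le n$, then this interval is disjoint from the interval of every other word of length $n$, as one sees at the first position where the words differ. Such an interval thus meets both $E$ and its complement. The union of these intervals decreases with $n$ and has measure $2\prod_{j\le n}(1-2/b_j)$. The intersection over $n$ is contained in $\partial E$.
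\end{proof}

\begin{theorem}\label{thm:sharp}
For all $d\ge1$, $s\in[0,1]$ and $\varepsilon>0$ there is a bounded set $\Omega\subset\R^d$ with spectrum $\Z^d$ such that
\[
\lambda(\Omega)=1,\qquad\lambda(\cl\Omega)\le2-s,\qquad\lambda(\intr\cl\Omega)\le s+\varepsilon.
\]
\end{theorem}

\begin{proof}
Taking a product with $[0,1]^{d-1}$ reduces the assertion to $d=1$. Choose $(b_j)$ with $\sum_j4/b_j<\varepsilon$. By Lemma~\ref{lem:hybrid}, $\lambda(\partial E)>2-\varepsilon$, and hence $\lambda(\intr E)<\varepsilon$. The set
\[
\Omega=[0,s)\cup\bigl([s,1)\cap E\bigr)\cup\bigl(1+([s,1)\setminus E)\bigr)
\]
is a fundamental domain of $\Z$. For $t\in[0,1)$, at least one of the points $t$ and $t+1$ belongs to $E$. Therefore $\Omega$ is contained in the compact set
\[
K=[0,s]\cup\bigl(E\cap([s,1]\cup[1+s,2])\bigr).
\]
We have $\lambda(K)\le2-s$ and $\intr K\subset[0,s]\cup\intr E$.
\end{proof}

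\subsection{Bases on hybrid Cantorvals}
Within the family~\eqref{eq:hybrid}, positive boundary measure is the only obstruction to the existence of a basis.

\begin{theorem}\label{thm:classification}
For the set~\eqref{eq:hybrid}, the following conditions are equivalent:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\sum_j1/b_j=\infty$;
\item $E$ tiles $\R$ by integer translations;
\item $E$ is spectral;
\item $E$ has a Riesz basis of exponentials;
\item $\lambda(\partial E)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (b) holds, then $\Z$ is a spectrum, and (c) clearly implies~(d). Theorem~\ref{thm:riesz} shows that (d) implies~(e), and Lemma~\ref{lem:hybrid} shows that (e) implies~(a).

Assume~(a), and let $T_n$ be the set~\eqref{eq:hybrid} for the sequence $(b_{n+j})_{j\ge1}$, so that $T_0=E$. Since $T_n\subset[0,2)$ and $T_n+\Z=\R$, we have
\[
\lambda(T_n)=1+\eta_n,\qquad\text{where}\quad\eta_n=\lambda(T_n\cap(T_n+1))\le1.
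\]
Moreover, $b_nT_{n-1}=D_n+T_n$ is a union of $b_n$ translates of $T_n$. Only the translates by $b_n-2$ and $b_n-1$ can meet, and their intersection has measure $\eta_n$. Thus $b_n(1+\eta_{n-1})=b_n(1+\eta_n)-\eta_n$, that is, $\eta_{n-1}=(1-1/b_n)\eta_n$. It follows that
\[
\eta_0\le\prod_{j=1}^n\Bigl(1-\frac1{b_j}\Bigr)\longrightarrow0.
\]
Hence $\lambda(E)=1$, and the covering $E+\Z=\R$ is a tiling.
\end{proof}

\subsection{Large orthogonal sets on Cantor sets}
By Corollary~\ref{cor:nowhere}, an orthogonal set for a Cantor set of positive measure has density zero. Discarding digits only at very sparse scales shows that no rate of decay is valid for all Cantor sets.

\begin{proposition}\label{prop:slow}
Let $\omega$ be a positive function with $\omega(R)\to0$ as $R\to\infty$. There are a Cantor set $K\subset[0,1]$ of positive measure and a set $\Lambda\subset\Z$, orthogonal for $K$, such that $\#(\Lambda\cap[0,R])\ge\omega(R)R$ for all large $R$.
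\end{proposition}

\begin{proof}
Put $s_j=2^{j+1}$ and $\theta_j=(s_1\cdots s_j)^{-1}$, with $\theta_0=1$. Choose integers $p_j\ge2$ so large that the numbers $q_j=\prod_{i\le j}p_is_i$, with $q_0=1$, satisfy $\omega(R)\le\theta_{j+1}$ whenever $j\ge1$ and $R\ge q_j$. Define
\[
A_j=\{0,\dots,s_j-2\}+s_j\{0,\dots,p_j-1\},\qquad K=\Bigl\{\sum_{j=1}^\infty\frac{a_j}{q_j}:a_j\in A_j\Bigr\}.
\]
At every scale at least two digits are kept and at least one is omitted, so $K$ is a Cantor set. With respect to Lebesgue measure on $[0,1]$, the digits in the mixed base $(p_js_j)$ are independent and uniformly distributed. Hence $\lambda(K)=\prod_j(1-1/s_j)>0$, and conditionally on $K$ the digits are independent and uniform on the sets $A_j$. It follows that $\widehat{\one}_K(\xi)$ contains the factor
\[
\frac1{p_j}\sum_{k=0}^{p_j-1}\exp\Bigl(-\frac{2\pi ik\xi}{p_jq_{j-1}}\Bigr),
\]
which vanishes on $q_{j-1}(\Z\setminus p_j\Z)$.

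Let $\Lambda$ consist of the finite sums $\sum_jk_jq_{j-1}$ with integers $0\le k_j<p_j$. If two such sums first differ at the index $j$, their difference lies in $q_{j-1}(\Z\setminus p_j\Z)$. Thus $\Lambda$ is orthogonal for $K$. Each interval $[kq_{j-1},(k+1)q_{j-1})$ with $0\le k<p_j$ contains $\theta_{j-1}q_{j-1}$ points of $\Lambda$. For $j\ge2$ and $q_{j-1}\le R<q_j$ we conclude that
\[
\#(\Lambda\cap[0,R])\ge\min\{\lfloor R/q_{j-1}\rfloor,p_j\}\,\theta_{j-1}q_{j-1}\ge\min\{\theta_{j-1}R/2,\ \theta_jq_j\}\ge\theta_jR\ge\omega(R)R.\qedhere
\]
\end{proof}

\end{document}
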